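\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,theorem}
\theoremstyle{change}
{\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem.}[subsection]
\newtheorem{cor}[thm]{Corollary.}
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{prop}[thm]{Proposition.}}
{\theorembodyfont{\rmfamily}\newtheorem{rem}[thm]{Remark.}}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill}$\Box$\vspace{1ex}}
\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
{\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bf}}\makeatother
\newcommand{\PP}{\mathbb P}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}\renewcommand{\AA}{\mathbb A}
\newcommand{\GG}{\mathbb G}\newcommand{\bQl}{\bar{\QQ}_\ell}
\newcommand{\F}{\mathcal F}\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}\newcommand{\Y}{\mathcal Y}
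\newcommand{\LL}{\mathcal L}\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}\newcommand{\Hp}{H^1_{\rm par}}
\newcommand{\GL}{{\rm GL}}\newcommand{\SL}{{\rm SL}}
\newcommand{\GSp}{{\rm GSp}}\newcommand{\Frob}{{\rm Frob}}
\numberwithin{equation}{subsection}

\title{On special linear groups over $\ell$-adic rings\\ as Galois groups over $\QQ(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the monodromy and the determinant of parabolic cohomology in linear systems of curves. We prove that if $A$ is any finite commutative ring, or any order in an $\ell$-adic field, then $\SL_n(A)$ is a regular Galois group over $\QQ(t)$ for all large $n$. More precisely, for a commutative ring $A$ finite over $\ZZ_\ell$, realizations with finitely many branch points exist for large $n$ if and only if $A[1/\ell]$ is reduced. We also obtain an adelic version and, for cyclotomic coefficients, an explicit bound on $n$.
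\end{abstract}

\tableofcontents

\section*{Introduction}

Let $Y$ be a smooth projective curve and let $\F$ be a lisse sheaf on a dense open subset, with inclusion $j$. The {\it parabolic cohomology} of $\F$ is
$$\Hp(Y,\F)=H^1(Y,j_*\F).$$
If $Y$ and $\F$ move in a family over an open subset of an affine space over $\QQ$, these groups form a lisse sheaf on the base. When its geometric and arithmetic monodromy groups agree, one obtains a regular Galois extension of $\QQ(t)$ with finitely many branch points. We then say that the group occurs {\it regularly with finite ramification} over $\QQ(t)$. The basic example of such a family is Katz' middle convolution \cite{K96}.

Using convolution, Dettweiler \cite[Thm.~II]{De} realized $\SL_{2n+1}(\FF_q)$ regularly for $q\equiv5\bmod8$ and $n>6+2\varphi((q-1)/4)$. He deduced this from the same statement for the ring of Witt vectors $W(\FF_q)$. Dettweiler and Reiter \cite{DR} later realized $\SL_n(W(\FF_q))$ for odd $q>3$ and $n>8\varphi(q-1)+11$. For realizations of ${\rm PSL}_n(\FF_q)$ over $\QQ$ in certain even dimensions, see Nesterov \cite{Ne}. These constructions start from sheaves with finite monodromy, so their traces lie in abelian number fields.

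We ask which coefficient rings can occur at all. All coefficient rings below are commutative. Our main result is the following (Cor.~\ref{local} and Thm.~\ref{converse}):\\

\noindent{\bf Theorem I.} {\it Let $\ell$ be any prime and let $A$ be a local profinite ring of residue characteristic $\ell$ whose $\ell$-power torsion is finite. The following are equivalent:
\begin{enumerate}
\item[\rm(i)] $A$ is a finite $\ZZ_\ell$-module and $A[1/\ell]$ is reduced.
\item[\rm(ii)] For all sufficiently large $n$, the group $\SL_n(A)$ occurs regularly with finite ramification over $\QQ(t)$.
\item[\rm(iii)] The same holds for some $n\ge2$.
\end{enumerate}}

In particular, (ii) holds for every finite ring and for the ring of integers of every finite extension of $\QQ_\ell$, whether ramified, non-abelian or dyadic. The implication from (i) to (ii) comes from a global result, in which one bound serves infinitely many primes (Thm.~\ref{global}):\\

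\noindent{\bf Theorem II.} {\it Let $R$ be an order in a CM field, stable under complex conjugation. Let $\mathcal S$ be a set of maximal ideals of $R$ which is disjoint from its conjugate. Then for all large $n$ the group $\prod_{\m\in\mathcal S}\SL_n(R_\m)$ occurs regularly with finite ramification over $\QQ(t)$. Here $R_\m$ denotes the completion.}\\

For instance, there is an absolute constant $n_0$ such that $\SL_n(\ZZ/N)$ occurs regularly whenever $n\ge n_0$ and all prime factors of $N$ are $\equiv1\bmod4$.

We do not compute the bounds in Theorems I and II, and we do not know whether they can be taken independent of the ring. For cyclotomic coefficients we have an explicit result (Thm.~\ref{explicit}):\\

\noindent{\bf Theorem III.} {\it Let $\ell$ be odd and let $A$ be a local $\ZZ_\ell$-algebra generated by roots of unity $\zeta_1,\dots,\zeta_r$ of orders $m_i>2$. Assume that no automorphism of the residue field sends the residue of every $\zeta_i$ to its inverse. Then $\SL_n(A)$ occurs regularly with finite ramification over $\QQ(t)$ for all $n\ge4\sum\varphi(m_i)+14$.}\\

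For $W(\FF_q)$ with $q>3$ odd, this gives $n\ge4\varphi(q-1)+14$, which improves on \cite{DR} for every such $q$. For $q>5$ it also contains the theorem of \cite{De}, see Cor.~\ref{witt}.

The article is organized as follows:
\begin{itemize}
\item Section~\ref{sec1} is topological. We show that in two kinds of linear systems the monodromy is the full special linear group over the coefficient ring.
\item In Section~\ref{sec2} we compute arithmetic determinants and construct the sheaves $\F$. To leave the cyclotomic range, we take $\F$ from a unitary Shimura variety with reflex field $\QQ$. A pencil of curves of genus $5$ with $41$ singular fibres allows us to reach every large rank.
\item In Section~\ref{sec3} we deduce the three theorems.
\end{itemize}

Several ideas are borrowed. Producing large monodromy from a single bad singularity goes back to Janssen \cite{Ja} and Beauville \cite{Be}. Elementary matrices were obtained from twisted cycles by Looijenga \cite{Lo}. Families of quadratic twists were studied by Katz \cite{K02} and Hall \cite{Ha}, and Zywina \cite{Zy} combined them with root numbers to realize orthogonal groups. Shimura curves serve as a source of non-abelian trace fields in \cite{FLQ}. The necessity in Theorem I rests on a standard weight argument, cf.~\cite{Li}.

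\section{Variations of parabolic cohomology}\label{sec1}

In this section all varieties are complex and carry the analytic topology.

\subsection{Conventions.}
A {\it coefficient ring} is a local ring $A$ which is a finite $\ZZ_\ell$-module for some prime $\ell$. A bar over a module, a linear map or a sheaf denotes reduction to the residue field. If $V$ is a free $A$-module, and $v\in V$, $\phi\in V^\vee$ have nonzero reductions and satisfy $\phi(v)=0$, we call
$$X(v,\phi)=\{1+a\,v\phi\mid a\in A\}$$
a {\it root group}. Matrix units are denoted by $e_{uv}$. We use two known results.
\begin{itemize}
\item[(L)] Let $X$ be smooth and connected and let $X\to\PP^N$ have finite fibres. If $X'$ is the preimage of a general linear subspace and $d=\dim X'\ge1$, then $\pi_i(X')\to\pi_i(X)$ is bijective for $i<d$ and onto for $i=d$ \cite[Part~II, 1.2 and 5.1]{GM}.
\item[(M)] Over a finite field, an irreducible subgroup of $\SL(V)$ which is generated by root groups is either $\SL(V)$ or contained in a symplectic group \cite{M67}, \cite{M69}.
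\end{itemize}

\subsection{A generation criterion.}

\begin{lem}\label{gen}
Let $V$ be a free module of finite rank over a coefficient ring $A$, and let $k\ge2$. Let $\delta:A^k\to V$ and $\delta^*:V\to A^k$ satisfy $\delta^*\delta=0$, with $\bar\delta$ injective and $\bar\delta^*$ onto. Let $H\le\GL(V)$ be a closed subgroup such that
\begin{enumerate}
\item[\rm(a)] $H$ contains $1+\delta a\delta^*$ for all $a\in M_k(A)$;
\item[\rm(b)] $H$ is topologically generated by the $H$-conjugates of $t=1+\delta\delta^*$;
\item[\rm(c)] $\bar V$ has neither invariants nor coinvariants under $H$.
\end{enumerate}
Then $H=\SL(V)$, and $H$ is generated by the conjugates of the elements in {\rm(a)}.
\end{lem}

\proof By (b) we have $H\le\SL(V)$. Let $W\ne0$ be an $H$-submodule of $\bar V$. By (b) and (c), $t$ acts nontrivially on $W$. So $\bar\delta^*W\neq0$, and by (a), $W$ contains the image of $\bar\delta$. Then $t$, and hence $H$, acts trivially on $\bar V/W$, so that $W=\bar V$.

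The elements in (a) are products of elements of the root groups $1+A\,\delta e_{uv}\delta^*$. The reductions of the groups belonging to $e_{11}$ and $e_{21}$ have the same axis and different centres, which is impossible in a symplectic group. By (M), $H$ maps onto $\SL(\bar V)$.

Let $H_0$ be generated by the $H$-conjugates of one of these root groups. It contains root groups $X(v,\phi)$ with arbitrarily prescribed reduction. Take two of them, $X(v,\phi)$ and $X(v',\phi')$, such that $\phi(v')$ and $\phi'(v)$ are units. They generate $\SL(Av\oplus Av')$, acting trivially on $\ker\phi\cap\ker\phi'$.

Suppose inductively that $V=V_0\oplus V_1$, where $V_0$ has rank $m\ge2$ and $V_1\ne0$, and that $\SL(V_0)\times1\le H_0$. Choose $X(v_0+v_1,\phi_0+\phi_1)\le H_0$ with $v_i\in V_i$, $\phi_i\in V_i^\vee$ and $\phi_0(v_0)=1$. Then $\phi_1(v_1)=-1$. So in a suitable basis $(b_i)$, adapted to the decomposition, $H_0$ contains
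$$1+(b_1+b_{m+1})(b_1^*-b_{m+1}^*).$$
This element conjugates $X(b_1,b_2^*)$ to $X(2b_1+b_{m+1},b_2^*)$, and $X(b_2,b_1^*)$ to $X(b_2,b_{m+1}^*)$. Thus $H_0$ contains $X(b_{m+1},b_2^*)$ and $X(b_2,b_{m+1}^*)$. Together with $\SL(V_0)$, these generate $\SL(V_0\oplus Ab_{m+1})$. By induction, $H_0=\SL(V)$.
\Endproof

\subsection{Twisted vanishing cycles.}\label{cycles}
Let $Y$ be a smooth connected projective curve of genus $g$ and let $\Sigma\subset Y$ be finite. Let $\F$ be a local system of free $A$-modules of rank $k$ on $Y\setminus\Sigma$, and put $V=\Hp(Y,\F)$. We call a local monodromy $\alpha_y$ {\it admissible} if the cokernel of $\alpha_y-1$ is free.

\begin{lem}\label{rank}
Let $A$ be a coefficient ring. Assume that all $\alpha_y$ are admissible and that $\bar\F$ has neither invariants nor coinvariants. Then $V$ is free of rank
$$k(2g-2)+\sum_{y\in\Sigma}{\rm rk}(\alpha_y-1).$$
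Moreover, $\bar V=\Hp(Y,\bar\F)$ and $\bar V^\vee=\Hp(Y,\bar\F^\vee)$.
\end{lem}

\proof The stalks of $j_*\F$ are free, and $j_*\F$ reduces to $j_*\bar\F$. So $R\Gamma(Y,j_*\F)$ is a perfect complex whose reduction has cohomology in degree one only. The remaining claims are the Euler--Poincar\'e formula and Poincar\'e duality.
\Endproof

Let $\Phi\subset Y\setminus\Sigma$ be a subsurface on which $\F$ is trivialized. A class $c\in H_1(\Phi,\ZZ)$ defines a map $\delta_c:A^k\to V$ by Poincar\'e duality, and a map $\delta_c^*:V\to A^k$ by evaluation on $c$. Both are additive in $c$. With suitable sign conventions, $\delta_c^*\delta_{c'}$ is the intersection number $\langle c,c'\rangle$, and the Dehn twist along a simple closed curve $c$ acts on $V$ and on $H_1(\Phi,\ZZ)$ by
$$t_c=1+\delta_c\delta_c^*\qquad\mbox{and}\qquad c'\mapsto c'+\langle c,c'\rangle c.$$

Below, $Y$ is a fibre of a family $(Y_s)$ over an affine space $T$, smooth over the complement $T^\circ$ of a hypersurface $D$. We write $H$ for the closure of the image of $\pi_1(T^\circ)$ in $\GL(V)$. A pair $(c,c')$ with $\langle c,c'\rangle=0$ is called {\it good} if
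$$1+\delta_c\,a\,\delta_{c'}^*\in H\quad\mbox{for all }a\in M_k(A).$$
For fixed $c'$, the classes $c$ for which $(c,c')$ is good form a group. Dehn twists in $\Phi$ which belong to $H$ permute the good pairs.

Let $I$ be a connected manifold of tuples $(s,x_1,\dots,x_r)$ such that the $x_i$ are the singular points of $Y_s$. Assume that they are nodes, that $\F$ is lisse near them, and that they are smoothed independently in $T$. Let $c_1,\dots,c_r$ be their vanishing cycles on a smooth fibre close to the base point of $I$.

\begin{lem}\label{twist}
Let $\gamma\in\pi_1(I)$, and let $\alpha_i$ be the monodromy of $\F$ along the loop traced by $x_i$. Then there is an $h\in H$ with
$$h\,\delta_{c_i}=\epsilon_i(\gamma)\,\delta_{c_i}\alpha_i,\qquad
\delta_{c_i}^*h^{-1}=\epsilon_i(\gamma)\,\alpha_i^{-1}\delta_{c_i}^*\qquad(1\le i\le r).$$
Here the character $\epsilon_i:\pi_1(I)\to\{\pm1\}$ records the interchange of the two branches at $x_i$.
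\end{lem}

\proof Along $I$, the divisor $D$ consists of $r$ transversal branches. So the complement of $D$ in an immersed tubular neighbourhood of $I$ fibres over $I$ with connected fibres, and $\gamma$ lifts to a loop in $T^\circ$. Along this loop, $c_i$ remains the core of a small annulus near $x_i$. Its orientation is fixed by the choice of a branch, and the trivialization of $\F$ on it is continued along the path of $x_i$.
\Endproof

\subsection{Curves on a surface.}\label{surface}
Let $S$ be a smooth connected projective surface, $B\ne\emptyset$ a reduced divisor, and $U=S\setminus B$. Let $\LL$ be a line bundle, $s_0$ a section, and $W=H^0(S,\LL(-B))$. We assume:
\begin{enumerate}
\item[(S1)] The divisor of $s_0$ meets $B$ transversally, in a finite set $\Sigma$ of smooth points of $B$.
\item[(S2)] $W\to H^0(Z,\LL|_Z)$ is onto for each subscheme $Z\subset U$ of length $\le13$.
\end{enumerate}
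For $s$ in the affine space $T=s_0+W$, let $Y_s$ be the divisor of $s$. Every $Y_s$ meets $B$ transversally in the same set $\Sigma$. Let $T^\circ$ be the set of those $s$ for which $Y_s$ is smooth.

\begin{prop}\label{big1}
Let $A=\prod A_i$ be a product of coefficient rings, possibly infinite. Let $\F=\prod\F_i$ be a local system of free $A$-modules of rank $k\ge3$ on $U$, whose monodromy is dense in $\SL_k(A)$. Assume for all $i$ that the local monodromy of $\F_i$ at the points of $\Sigma$ is admissible, and that
$$H^1(U,\bar\F_i)=H^1(U,\bar\F_i^\vee)=0.$$
Then the modules $V_i=\Hp(Y_s,\F_i)$ are free, of the rank given in Lemma~\ref{rank}, and $H=\prod\SL(V_i)$.
\end{prop}

\proof {\it The discriminant.} By (L), the curve $Y_s\cap U$ is connected and $\pi_1(Y_s\cap U)\to\pi_1(U)$ is onto for general $s$. By local triviality, this holds for all $s\in T^\circ$. So Lemma~\ref{rank} applies.

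By (S2), the pairs $(s,x)$ with $Y_s$ singular at $x$ form an affine bundle over $U$. Hence $D=T\setminus T^\circ$ is irreducible. Prescribe the $3$-jet of $s$ at one point to be that of an ordinary triple point, which imposes ten conditions. A singularity at a given further point imposes three more independent conditions. So some $Y_s$ has an ordinary triple point and no other singularity, and by (S2) the family is versal there.

This singularity, of type $D_4$, deforms to the three nodes of a triangle. Its Milnor fibre $\Phi$ contains the disjoint vanishing cycles $c_1,c_2,c_3$ of these nodes, and a fourth vanishing cycle $c_0$ with $\langle c_i,c_0\rangle=1$ for $i=1,2,3$, see \cite{AC}. We trivialize $\F$ on the Milnor ball and put $t_i=t_{c_i}\in H$. Since $D$ is an irreducible hypersurface in an affine space, $H$ is topologically generated by the conjugates of $t_2$.

{\it Invariants.} Let $\mathcal G$ be one of the sheaves $\bar\F_i$, $\bar\F_i^\vee$. The variety
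$$\Y=\{(x,s)\in U\times T\mid s(x)=0\}$$
is an affine bundle over $U$, so $H^1(\Y,\mathcal G)=0$. Let $\Y_D$ be its reduced part over $D$. The Gysin sequence embeds $H^1(\Y\setminus\Y_D,\mathcal G)$ into $H^0(\Y_D^{\rm sm},\mathcal G)$.

Now $\Y_D$ is dominated by the variety of triples $(x,x',s)$ with $x\ne x'$, $s(x)=0$ and $Y_s$ singular at $x'$. This is an affine bundle over $U^2$ minus the diagonal. So $\Y_D$ is irreducible, and $\pi_1(\Y_D^{\rm sm})\to\pi_1(U)$ is onto. It follows that $H^1(\Y\setminus\Y_D,\mathcal G)=0$. As $H^0(Y_s\cap U,\mathcal G)=0$, the Leray spectral sequence shows that $H^1(Y_s\cap U,\mathcal G)$ has no invariants under $\pi_1(T^\circ)$. Neither has its subspace $\Hp(Y_s,\mathcal G)$. This proves condition (c) of Lemma~\ref{gen} for each $V_i$.

{\it Good pairs.} We have $t_0t_1t_2t_3^{-1}(c_0)=c_1+c_2-c_3$. Let $\delta_i,\delta_i^*$ $(i=1,2,3)$ be the maps attached to $c_1,c_2,-c_3$. Then $1+\sum_{i,j}\delta_i\delta_j^*\in H$, and all products $\delta_i^*\delta_j$ vanish.

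The manifold $I$ of members with exactly three ordered nodes is a dense open subset of an affine bundle over a dense open subset of $U^3$. So $\pi_1(I)\to\pi_1(U)^3$ is onto. The group $\SL_k(A)$ is topologically perfect. Hence the commutator subgroup of $\pi_1(I)$, on which the $\epsilon_i$ are trivial, has dense image in $\SL_k(A)^3$. By Lemma~\ref{twist}, the closed additive group
$$\mathfrak n=\Big\{\nu\in\sum_{i,j}\delta_iM_k(A)\delta_j^*\ \Big|\ 1+\nu\in H\Big\}$$
contains $\nu(\alpha_1,\alpha_2,\alpha_3)=\sum\delta_i\alpha_i\alpha_j^{-1}\delta_j^*$ for all $\alpha_i\in\SL_k(A)$. It therefore contains
\begin{multline*}
\nu(\alpha,\beta,1)-\nu(\alpha,1,1)-\nu(1,\beta,1)+\nu(1,1,1)\\
=\delta_1(\alpha-1)(\beta^{-1}-1)\delta_2^*+\delta_2(\beta-1)(\alpha^{-1}-1)\delta_1^*.
\end{multline*}
For $\alpha=1+\lambda e_{13}$ and $\beta=1-e_{32}$, with $\lambda\in A$, this equals $\lambda\delta_1e_{12}\delta_2^*$. By Lemma~\ref{twist} again, the group of all $a$ with $\delta_1a\delta_2^*\in\mathfrak n$ is stable under left and right multiplication by $\SL_k(A)$. So it is $M_k(A)$. By symmetry, $(c_i,c_j)$ is good for all distinct $i,j\in\{1,2,3\}$.

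In particular, $(c_2-c_3,c_1)$ is good. The element $(t_2t_0)^{-1}t_1t_0$ fixes $c_2-c_3$ and sends $c_1$ to $c_2$. So $(c_2-c_3,c_2)$ is good. Adding $(c_3,c_2)$, we see that $(c_2,c_2)$ is good.

Since $\langle c_2,c_0\rangle=1$, the map $\delta_2$ is split injective and $\delta_2^*$ is onto. Thus Lemma~\ref{gen} applies to the image of $H$ in each $\GL(V_i)$. For $a\in M_k(A_i)$, the element $1+\delta_2a\delta_2^*$ of $H$ and its conjugates are trivial in all other factors. So $H$ contains each factor $\SL(V_i)$. As $H$ is closed, the claim follows.
\Endproof

\subsection{Quadratic twists.}
Let $b\in\CC[x]$ be squarefree and let $U=\AA^1\setminus\{b=0\}$. Fix $d\ge\deg b+5$ and an invertible residue class modulo $b$. Let $T$ be the affine space of monic polynomials of degree $d$ in this class, and let $T^\circ$ consist of the squarefree ones. We write $\K_f$ for the rank one sheaf attached to $\sqrt f$.

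\begin{prop}\label{big2}
Let $A$ be a coefficient ring with $\ell$ odd, and let $\F$ be a local system of free $A$-modules of rank $k\ge2$ on $U$. Assume that the pairs $(\alpha,\alpha^{-1})$, with $\alpha$ in the monodromy group of $\F$, span $M_k(A)^2$ over $\ZZ_\ell$. Assume also that all local monodromies of $\F\otimes\K_f$ are admissible for $f\in T^\circ$. Then $V=\Hp(\PP^1,\F\otimes\K_f)$ is free, and the image of $\pi_1(T^\circ)$ is dense in $\SL(V)$.
\end{prop}

\proof The sheaf $\bar\F\otimes\K_f$ is irreducible of rank $\ge2$ for every $f\in T$. In particular, Lemma~\ref{rank} applies. As before, $D=T\setminus T^\circ$ is irreducible.

The variety $\Y=\{(x,f)\in U\times T\mid f(x)\ne0\}$ is the product of $U$, an affine space, and $\GG_m$ with coordinate $f(x)$. So $\bar\F\otimes\K_f$ has no cohomology on $\Y$. It has no sections on $\Y_D^{\rm sm}$, because it has none on the fibres over $D$. The same holds for its dual. The Gysin and Leray arguments above now show that $\bar V$ has neither invariants nor coinvariants.

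The module $V$ is the anti-invariant part of $\Hp(Y_f,\F)$, where $Y_f$ is the curve $y^2=f(x)$. All vanishing cycles are anti-invariant, so the formulas of Section~\ref{cycles} hold on $V$. For any $x_1,x_2\in U$, equal or not, $T$ contains a pencil
$$(x-x_1)^2(x-x_2)^2(f_1+\lambda b),$$
and for general $\lambda$ the last factor is squarefree and nonzero at $x_1,x_2$. For $x_1=x_2$ this gives a singularity of type $A_3$, at which the family is versal. Its Milnor fibre contains the vanishing cycles $c_1,c_2$ of two simultaneous nodes, and a vanishing cycle $c_0$ with $\langle c_i,c_0\rangle=1$. We write $t_i$, $\delta_i$, $\delta_i^*$ for the associated maps.

The element $(t_0t_1)^3$ sends $c_1$ to $-c_1$ and $c_2$ to $c_2-2c_1$. Hence $H$ contains
$$t_{c_2-2c_1}\,t_2^{-1}t_1^{-4}=1-2(\delta_1\delta_2^*+\delta_2\delta_1^*).$$
The fundamental group of the manifold of members with two ordered nodes maps onto $\pi_1(U)^2$. By Lemma~\ref{twist}, $H$ contains $1\pm2(\delta_1\alpha\delta_2^*+\delta_2\alpha^{-1}\delta_1^*)$ for all $\alpha$ in the monodromy group of $\F$. By our assumption, $(c_2,c_1)$ is good. Applying $(t_0t_1)^3$ shows that $(c_2-2c_1,c_1)$ is good. Since $2$ is a unit, $(c_1,c_1)$ is good, and Lemma~\ref{gen} applies.
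\Endproof

\section{\'Etale sheaves and their determinants}\label{sec2}

\subsection{The product formula.}
Let $Y$ be a smooth projective geometrically connected curve of genus $g$ over $\FF_p$, where $p\neq\ell$. Let $\F$ be a lisse $\bQl$-sheaf of rank $k$ on $Y\setminus\Sigma$, without geometric invariants or coinvariants. Fix a rational differential $\omega\neq0$ and a nontrivial additive character of $\FF_p$. Laumon's theorem \cite[3.2.1.1]{Lau} states that
\begin{equation}\label{product}
\varepsilon(\F):=\det(-\Frob\mid\Hp(Y_{\bar\FF_p},\F))=p^{k(1-g)}\prod_v\varepsilon_v(\F),
\end{equation}
where $\Frob$ is the geometric Frobenius. The same formula holds for $H^1_c$ of $Y\setminus\Sigma$ if, for $v\in\Sigma$, one replaces $\varepsilon_v(\F)$ by
$$\varepsilon_{0,v}(\F)=\varepsilon_v(\F)\det(-\Frob_v\mid\F^{I_v}).$$
Let $q_v$ be the order of the residue field and $a_v$ the conductor exponent. The local constants have the following properties \cite[\S5]{D73}:
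\begin{itemize}
\item $\varepsilon_v(\bQl)=q_v^{v(\omega)}$, and $\varepsilon_{0,v}$ is multiplicative in exact sequences.
\item If $\mathcal M$ is unramified of rank $m$, then
$$\varepsilon_v(\F\otimes\mathcal M)=\varepsilon_v(\F)^m\det(\Frob_v\mid\mathcal M)^{a_v(\F)+k\,v(\omega)}.$$
\item If $\chi$ is a tame ramified character and $\omega$ has a simple pole with residue $1$ at $v$, then $\varepsilon_v(\chi)=\pm\tau(\chi)/q_v$. Here $\tau(\chi)$ is the Gauss sum of $\chi^{-1}$ on the residue field.
\end{itemize}
For a sheaf over $\QQ$ which extends to a model over some $\ZZ[1/N]$, cohomology commutes with reduction at almost all $p$. By Chebotarev's theorem, \eqref{product} then determines the determinant of $\Hp$ as a character of $G_\QQ$.

\subsection{Sheaves with unipotent local monodromy.}

\begin{prop}\label{det1}
Let $Y$ be a smooth projective geometrically connected curve over $\QQ$. Let $\F$ be a lisse $\bQl$-sheaf of rank $2m$ on $Y\setminus\Sigma$ which extends to a model over some $\ZZ[1/N]$. Assume that $\det\F=\bQl(m)$, that all local monodromies are unipotent, and that $\F$ has no geometric invariants or coinvariants. Then
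$$\det\Hp(Y_{\bar\QQ},\F)\simeq\det\Big(\bigoplus_{y\in\Sigma(\bar\QQ)}\F^{I_y}\Big)^{-1}\otimes\bQl\big(m\,|\Sigma(\bar\QQ)|\big).$$
\end{prop}

\proof Reduce modulo a large prime $p$. For $v\notin\Sigma$ we have $\varepsilon_v(\F)=q_v^{m\,v(\omega)}$. For $v\in\Sigma$ the local representation has unramified semisimplification and even rank, so $\varepsilon_{0,v}(\F)=q_v^{m\,v(\omega)-m}$. The divisor of $\omega$ has degree $2g-2$, and $H^1_c$ has even dimension. Hence $\det(\Frob\mid H^1_c)=p^{-m|\Sigma(\bar\QQ)|}$. Now use the exact sequence $0\to\bigoplus\F^{I_y}\to H^1_c\to\Hp\to0$.
\Endproof

\subsection{Some sheaves of rank two.}\label{ranktwo}
Let $\ell$ be odd, let $m_1,\dots,m_r>2$, and put $\sigma=\sum\varphi(m_i)$. Let $A$ be a local factor of the group ring $\ZZ_\ell[\prod\ZZ/m_i]$. We write $\zeta_i\in A$ for the images of the generators, and we assume that all $\zeta_i-1$ are units.

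Choose pairwise non-conjugate generators $\theta_i$ of the fields $\QQ(\mu_{m_i})$, such that $\theta_i$ and $\theta_i-1$ are squares in $\QQ(\mu_{m_i})$. One can take $\theta_i=(w+w^{-1})^2/4$ for a general element $w$ of the field. Let $Q\in\QQ[x]$ be the product of their minimal polynomials. It has degree $\sigma$.

Fix surjections $\iota_i:\mu_{m_i}\to\langle\zeta_i\rangle$, and attach to the root $\rho(\theta_i)$ of $Q$ the inertia character $\iota_i\circ\rho^{-1}$, for $\rho\in{\rm Gal}(\QQ(\mu_{m_i})/\QQ)$. The product of these characters is trivial because $m_i>2$, and the assignment is Galois invariant. It therefore defines a rank one $A$-sheaf $\N$ on $\PP^1_\QQ\setminus\{Q=0\}$, which we normalize to have trivial Galois action on its stalk at $\infty$. This is the classical construction of abelian covers, cf.~\cite[I.5.1]{MM}.

The elliptic curve $y^2=z(z^2+2z+x)$ over $\QQ(x)$ has discriminant $64x^2(1-x)$. Its bad fibres are of type ${\rm I}_2$, ${\rm I}_1$, ${\rm III}^*$ at $0,1,\infty$. Fix $e\in\{0,1\}$, and let $\E_f$ be the $\ell$-adic Tate module of its quadratic twist by $x^ef(x)$.

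\begin{prop}\label{det2}
Let $f\in\QQ[x]$ be monic and squarefree of degree $d$, with
\begin{equation}\label{cong}
f(0)=1,\quad f(1)=(-1)^d(-2)^e,\quad x^{1+e}(x-1)(fQ')^2\equiv1\bmod Q.
\end{equation}
Then for every homomorphism $A\to\bQl$ of $\ZZ_\ell$-algebras, $G_\QQ$ acts with determinant $1$ on $\Hp(\PP^1_{\bar\QQ},\E_f\otimes\N)\otimes_A\bQl$.
\end{prop}

\proof Extend scalars to $\bQl$, reduce modulo a large prime $p$, and take $\omega=dQ/Q$. Put $P=x^{1+e}(x-1)(fQ')^2$. We compare the local constants of $\E_f\otimes\N$ with those of $\E_f$.

At $\infty$ they agree. At a finite place $v\nmid Q$ we have $a_v(\E_f)+2v(\omega)=v(P)$, so their ratio is $\N(\Frob_v)^{v(P)}$. Since $P\equiv1\bmod Q$, the product of these ratios is $1$ by class field theory. At $v\mid Q$ the ratio is $\tau(\N_v)^2/q_v$. The places dividing $Q$ are the primes above $p$ of the fields $\QQ(\mu_{m_i})$. Complex conjugation permutes them and inverts the characters of the residue fields. Therefore
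$$\prod_{v\mid Q}\tau(\N_v)^2/q_v=\prod_{v\mid Q}\tau(\N_v)\tau(\N_v^{-1})/q_v=\prod_{v\mid Q}\N_v(-1)=1,$$
again by class field theory. So $\varepsilon(\E_f\otimes\N)=\varepsilon(\E_f)$, which is the root number of the twisted elliptic curve.

The local root numbers are $-1$ for split and $+1$ for nonsplit multiplicative reduction. They are $\big(\frac{-1}{q_v}\big)$ for the types ${\rm I}_j^*$, and $\big(\frac{-2}{q_v}\big)$ for the types ${\rm III}$ and ${\rm III}^*$, see \cite{Ro}. The reduction at $1$ is split if and only if $-f(1)$ is a square. For $e=0$, the reduction at $0$ is split if and only if $2f(0)$ is a square. Thus
$$\varepsilon(\E_f)=\Big(\frac{(-1)^df(0)f(1)}p\Big)\ \ (e=0),\qquad
\varepsilon(\E_f)=-\Big(\frac{(-1)^{d+1}2f(1)}p\Big)\ \ (e=1).$$
In both cases this is $(-1)^e$. The cohomology group has dimension
\begin{equation}\label{dim}
-4+(1+e)+1+2+2\sigma+2d=2\sigma+2d+e,
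\end{equation}
so Frobenius has determinant $1$.
\Endproof

\subsection{A sheaf of rank ten.}
Let $R$ be a conjugation-stable order in a CM field $E$, let $\mathcal S$ be as in Theorem~II, and put $A=\prod_{\m\in\mathcal S}R_\m$. Let $J$ be the standard symplectic matrix of size $10$, and let $\alpha^\dagger$ denote the conjugate transpose. Set
$$\Gamma=\{\alpha\in\SL_{10}(R)\mid\alpha^\dagger J\alpha=J\}.$$
This is an arithmetic subgroup of a special unitary group of rank $5$ over the maximal real subfield of $E$.

\begin{lem}\label{vanish}
The group $\Gamma$ is dense in $\SL_{10}(A)$. For $\m\in\mathcal S$, its first cohomology with coefficients in $(R/\m)^{10}$, or in the dual module, vanishes.
\end{lem}

\proof By strong approximation, the closure $\Gamma'$ of $\Gamma$ in $\SL_{10}(\hat R)$ is defined by the equation $\alpha^\dagger J\alpha=J$. It is a product over the conjugation orbits of maximal ideals, and the factor at the orbit of $\m\in\mathcal S$ is $\SL_{10}(R_\m)$. This gives the first claim.

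A cocycle $c$ satisfies
\begin{equation}\label{comm}
(\alpha-1)c(\beta)=(\beta-1)c(\alpha)\quad\mbox{whenever }\alpha\beta=\beta\alpha.
\end{equation}
In odd characteristic, taking $\beta=-1$ shows that $c$ is a coboundary. In characteristic $2$, extend $c$ to the profinite completion $\hat\Gamma$. The kernel of $\hat\Gamma\to\Gamma'$ is central, because the rank is at least $2$ \cite{Ra}. The module has no invariants. So by \eqref{comm}, $c$ vanishes on this kernel, and then on the product of the other factors of $\Gamma'$. Hence $c$ comes from $\SL_{10}(R_\m)$.

Put $u=\left(\begin{smallmatrix}0&-1\\1&-1\end{smallmatrix}\right)$ and $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Then $u$ has order $3$ and $wu=u^{-1}w$. After subtracting a coboundary, $c$ vanishes on the block diagonal group $\langle u\rangle^5$, which has odd order. By \eqref{comm}, it vanishes on the centralizer of each element ${\rm diag}(u^{\pm1},\dots,u^{\pm1})$, as these have no fixed vectors. Such centralizers contain the block elementary matrices with entry in $R_\m[u]$ or in $R_\m[u]w$. These two modules span $M_2(R_\m)$, and block elementary matrices generate $\SL_{10}(R_\m)$. So $c=0$.
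\Endproof

Plane quintics which are singular at a fixed rational point form a very ample linear system on the blow-up of $\PP^2$ at this point. It has genus $5$ and self-intersection $21$. We fix a Lefschetz pencil in it over $\QQ$. Its total space has Euler number $4+21$, so there are $25-2(2-10)=41$ singular fibres. The vanishing cycles are conjugate and span the first homology of a smooth fibre. So they are non-separating, and in particular primitive.

Let $C^\circ\subset\PP^1_\QQ$ be the complement of the $41$ points, and let $\mathcal T$ be the adelic Tate module of the relative Jacobian over $C^\circ$. Its local monodromies $\alpha_y$ are admissible and unipotent over every coefficient ring, and ${\rm rk}(\alpha_y-1)=1$.

\begin{prop}\label{source}
There exist an integral projective surface $S^*$ over $\QQ$, a smooth geometrically connected open subset $U_0$ with finite complement, and a lisse sheaf $\F$ of free $A$-modules of rank $10$ on $U_0$, with the following properties:
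\begin{enumerate}
\item[\rm(i)] $\pi_1(U_0(\CC))=\Gamma$, and this group acts on $\F$ in the natural way.
\item[\rm(ii)] $S^*$ contains disjoint curves $C_0,\dots,C_{20}\simeq\PP^1_\QQ$ with $C_i\cap U_0=C^\circ$, on which $\F$ restricts to $\mathcal T\otimes A$.
\item[\rm(iii)] $\det\F=A(5)$, and each factor $\F_\m$ extends to a model over some $\ZZ[1/N]$.
\end{enumerate}
\end{prop}

\proof Let $G$ be the $\QQ$-group of all $\alpha\in{\rm Res}_{E/\QQ}\GL_{10}$ with $\alpha^\dagger J\alpha=\nu J$ and $\det\alpha=\nu^5$ for some $\nu\in\GG_m$. Its derived group is the simply connected group $\ker\nu$. The form $\psi={\rm Tr}_{E/\QQ}(x^\dagger Jy)$ on $E^{10}$ is the tensor product of the standard symplectic form with a positive definite form. So the inclusions $\GSp_{10}\subset G\subset\GSp(\psi)$ extend the Siegel datum to a Shimura datum $(G,X)$ of Hodge type, with reflex field $\QQ$. We use its canonical model, which is compatible with these inclusions \cite{D71}.

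Let $K=G(\AA_f)\cap\GL_{10}(\hat R)$, let $K'$ be a neat open normal subgroup, and put $\Delta=K/K'$. The Baily--Borel compactification ${\rm Sh}_{K'}^*$ and the action of $\Delta$ on it are defined over $\QQ$ \cite[Ch.~12]{Pi}. All signatures are $(5,5)$, so the boundary has codimension $\ge25-16$.

We remove the fixed points of $\Delta$ as in the Godeaux--Serre construction. Let $\mathbf P$ be the projective space of the representation $\QQ[\Delta]^3$. Let $\mathbf P^\circ$ be the locus where $\Delta$ acts freely; its complement has codimension $\ge3$. Put
$$M=\big(({\rm Sh}_{K'}\times\mathbf P^\circ)/\Delta\big)\times\PP^3\ \subset\
M^*=\big(({\rm Sh}^*_{K'}\times\mathbf P)/\Delta\big)\times\PP^3.$$
Then $M$ is smooth, and $M^*\setminus M$ has codimension $\ge3$. Since $\nu(K)=\hat\ZZ^\times$, strong approximation gives
$$M(\CC)=\Gamma\backslash\big(X^+\times\mathbf P^\circ(\CC)\big)\times\PP^3(\CC),$$
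where $X^+$ is a component of $X$. Here $\Gamma$ acts freely on a simply connected space, so $\pi_1(M(\CC))=\Gamma$.

The tower of Shimura varieties defines a $K$-torsor on $M$ over $\QQ$. Let $\F$ be the sheaf associated with $K\to\GL_{10}(A)$. On a finite \'etale cover of $M$, each $\F_\m$ is a direct summand of the Tate module of an abelian scheme. So it extends to a model over some $\ZZ[1/N]$.

The Jacobian of the pencil gives a $\GSp_{10}(\hat\ZZ)$-torsor over $C^\circ$, with an equivariant map to the Siegel tower and hence to the tower of $G$. Twist $\QQ[\Delta]^3$ by this torsor. The result is a vector bundle on the affine curve $C^\circ$, and a general section of it avoids the zero section and the cone over $\mathbf P\setminus\mathbf P^\circ$. We obtain a morphism from $C^\circ$ to the first factor of $M$, along which $\F$ pulls back to $\mathcal T\otimes A$.

Combine this morphism with the parametrizations of $21$ disjoint lines in $\PP^3_\QQ$, and take closures in $M^*$. This gives disjoint curves $C_i\simeq\PP^1$. The $41$ points lie outside $M$, since $\F$ ramifies there. The character of $\pi_1(M)$ defined by $\nu$ is geometrically trivial. By the Weil pairing it is cyclotomic on $C^\circ$, and hence on $M$. So $\det\F=A(5)$.

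Finally, cut $M^*$ by $\dim M-2$ general hypersurfaces over $\QQ$, of the same large degree, which contain $C=\bigcup C_i$. Let $U_0$ be the part of the intersection in $M$, and $S^*$ its closure. The surface $U_0$ is smooth by Bertini's theorem for sections containing a smooth curve \cite{KA}. Outside $C$, the intersection misses $M^*\setminus M$ for reasons of dimension, so $S^*\setminus U_0$ is finite. The forms of the chosen degree which vanish on $C$ embed $M\setminus C$. By (L), over $\CC$ the surface $U_0\setminus C$ is connected and
$$\pi_1(U_0\setminus C)\simeq\pi_1(M\setminus C)=\Gamma.$$
This isomorphism factors through the surjection $\pi_1(U_0\setminus C)\to\pi_1(U_0)$, which proves (i).
\Endproof

\section{Galois realizations}\label{sec3}

\subsection{Regular extensions with finite ramification.}
A profinite group $H$ occurs {\it regularly with finite ramification} over $\QQ(t)$ if there are a dense open subset $X\subset\PP^1_\QQ$ and a continuous homomorphism $\pi_1(X)\to H$ which maps $\pi_1(X_{\bar\QQ})$ onto $H$.

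This property passes to quotients. It also passes to finite products. Indeed, the branch loci can be made disjoint by automorphisms of $\PP^1_\QQ$, and then the extensions are linearly disjoint over $\bar\QQ(t)$.

\begin{lem}\label{line}
Let $T^\circ$ be a dense open subset of an affine space over $\QQ$, and let $\V$ be a lisse sheaf of free $A$-modules on it with geometric monodromy group $\SL_n(A)$. If $G_\QQ$ acts trivially on $\det\V_s$ for some $s\in T^\circ(\QQ)$, then $\SL_n(A)$ occurs regularly with finite ramification over $\QQ(t)$.
\end{lem}

\proof The determinant is geometrically trivial, and trivial at $s$, so it is trivial. By (L), restriction to a general line over $\QQ$ preserves the geometric monodromy group.
\Endproof

\subsection{Orders in CM fields.}

\begin{thm}\label{global}
Let $R$ and $\mathcal S$ be as in Theorem~II, and let $A=\prod_{\m\in\mathcal S}R_\m$. Then $\SL_n(A)$ occurs regularly with finite ramification over $\QQ(t)$ for all large $n$.
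\end{thm}

We first record the consequence needed for Theorem~I.

\begin{cor}\label{local}
The same holds for every ring $A$ which is finite over $\ZZ_\ell$ with $A[1/\ell]$ reduced, and for every finite ring $A$.
\end{cor}

\proof We may assume that $A$ is local and finite over $\ZZ_\ell$. Write $A=P/I$ with $P=\ZZ_\ell[x_1,\dots,x_r]$. If $\ell^N$ kills the torsion of $A$, then $I=I_1\cap I_2$, where $P/I_1=A/A_{\rm tors}$ and $P/I_2=A/\ell^N$. The ideal $I_2$ contains monic polynomials $h_i(x_i)$. After changing them modulo $\ell^N$, we may take them separable over $\QQ_\ell$. Then
$$A'=P/\big(I_1\cap(h_1,\dots,h_r)\big)$$
is an order in an \'etale $\QQ_\ell$-algebra, and it maps onto $A$.

By weak approximation and Krasner's lemma, there is a totally real field $F$ with $F\otimes\QQ_\ell\simeq A'[1/\ell]$. The order $O=\OO_F\cap A'$ satisfies $O\otimes\ZZ_\ell=A'$. Let $F_0$ be an imaginary quadratic field in which $\ell$ splits, and put $R=O\otimes\OO_{F_0}$. Then $R\otimes\ZZ_\ell=A'\times A'$, and conjugation interchanges the two factors. So $A$ is a quotient of $R_\m$ for a maximal ideal $\m$ which differs from its conjugate.
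\Endproof

\noindent{\bf Proof of the theorem:} Take $S^*$, $U_0$, $\F$ and the $C_i$ from Prop.~\ref{source}. Choose a resolution $\tilde S\to S^*$ over $\QQ$ which is an isomorphism over $U_0$. We may assume that $B_0=\tilde S\setminus U_0$ is a divisor, which the strict transforms of the $C_i$ meet transversally at smooth points. Let $\Theta$ be the pullback of a hyperplane section of $S^*$. Given a large $n$, write
$$n=20(g-1)+41a,\qquad1\le a\le20,$$
and put $Y_0=C_1+\dots+C_a$. All implied constants below are independent of $n$.

{\it The genus.} The arithmetic genus of $Y_0+N\Theta$ is a quadratic polynomial in $N$ with positive leading coefficient. Take the least $N\ge0$ for which it is at least $g$, and write it as $g+z$. Then $N\to\infty$ with $n$, and $0\le z=O(N)$. We lower the genus by imposing $z$ nodes. By the four squares theorem,
$$z=(a_1^2+a_2^2+a_3^2+a_4^2)\,\Theta^2+z',\qquad a_j\ge0,\quad0\le z'<\Theta^2.$$
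For each $a_j\neq0$, intersect $S^*$ with two general hypersurfaces of degree $a_j$ over $\QQ$. Let $Z$ be the union of these intersections and of $z'$ rational points of $C_0\cap U_0$. Then $Z\subset U_0\setminus Y_0$ is reduced of degree $z$. Its ideal sheaf $\mathcal I_Z$ on $S^*$ is the product of the ideal sheaves of the pieces. So $\mathcal I_Z(b)$ is globally generated for $b=\sum a_j+z'=O(\sqrt N)$.

{\it The linear system.} Let $S$ be the blow-up of $\tilde S$ along $Z$, with exceptional divisor $B_1$. Put
$$B=B_0+B_1,\qquad U=S\setminus B=U_0\setminus Z,\qquad\LL=\OO(Y_0+N\Theta-2B_1).$$
The members of $|\LL|$ have arithmetic genus $g$. For large $n$ we have $N\ge2b$, so $\mathcal I_Z^2(N)$ is globally generated. A general section of it over $\QQ$ is nonzero on $S^*\setminus U_0$ and has nondegenerate quadratic part at each point of $Z$. Its product with the equation of $Y_0$ defines a section $s_0$ of $\LL$ which satisfies (S1). The set $\Sigma$ consists of the $41a$ points of $Y_0\cap B_0$ and of $2z$ points of $B_1$.

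Fix $c$, independent of $n$, such that $\OO(Y_0-B_0+c\Theta)$ is generated over $U_0$ by global sections. This is possible by Serre's theorem, applied to the direct image on $S^*$. In the decomposition
$$\LL(-B)=\OO(Y_0-B_0+c\Theta)\otimes\OO(b\Theta-B_1)^{\otimes3}\otimes\OO\big((N-c-3b)\Theta\big),$$
the first two factors have no base points on $U$. For large $n$ we have $N-c-3b\ge12$. Then the last factor separates subschemes of $U$ of length $\le13$, and (S2) follows.

{\it The monodromy.} The groups $\Hp(Y_s,\F)$ form a lisse sheaf $\V$ on $T^\circ$ over $\QQ$. We have $\pi_1(U(\CC))=\Gamma$. The local monodromy of $\F$ is trivial along $B_1$, and at the points of $Y_0\cap B_0$ it is that of the pencil. By Lemma~\ref{vanish}, Prop.~\ref{big1} applies. So $\V$ has rank $10(2g-2)+41a=n$, and its geometric monodromy group is $\SL_n(A)$.

{\it The determinant.} Let $s\in T^\circ(\QQ)$. Each $R_\m$ embeds into a product of $\ell$-adic fields, so we can use Prop.~\ref{det1} with $m=5$.

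At a point $y\in\Sigma\cap B_1$, the module $\F^{I_y}=\F_y$ has determinant $A(5)$. Its rank is even, so the permutation of these points introduces no sign. Hence they contribute trivially to $\det\V_s$.

At $y\in\Sigma\cap B_0$, the module $\F^{I_y}$ is the stalk of the direct image of $\F$ on $S$. It is the same for all curves through $y$ which are transversal to $B_0$, so it can be computed on $Y_0$. There it is an extension of the Tate module of a Jacobian of dimension $4$ by that of a one-dimensional torus. Its determinant is therefore $A(5)$, up to a character of order at most $2$.

Each of the $a$ curves in $Y_0$ makes the same contribution. So $\det\V_s=\eta^a$ for a character $\eta:G_\QQ\to A^\times$ with $\eta^2=1$. The sheaf $\V\otimes\eta^a$ has the same geometric monodromy as $\V$, and its determinant at $s$ is $\eta^{a(n+1)}$. This is trivial, because $a\equiv n\bmod2$. Lemma~\ref{line} completes the proof.
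\Endproof

\subsection{An explicit bound.}

\begin{thm}\label{explicit}
Let $A$ be as in Theorem~III and let $\sigma=\sum\varphi(m_i)$. Then $\SL_n(A)$ occurs regularly with finite ramification over $\QQ(t)$ for all $n\ge4\sigma+14$.
\end{thm}

\begin{cor}\label{witt}
Let $q>3$ be odd. The conclusion holds in the following cases:
\begin{enumerate}
\item[\rm(i)] $A=W(\FF_q)$ and $n\ge4\varphi(q-1)+14$;
\item[\rm(ii)] $A=W(\FF_q)$ with $q\equiv5\bmod8$, $q>5$, and $n\ge4\varphi((q-1)/4)+14$;
\item[\rm(iii)] $A$ is a finite local ring with residue field $\FF_q$, and $n\ge4|A|+14$.
\end{enumerate}
\end{cor}

\proof Inversion on $\FF_q^\times$ is not induced by a field automorphism, since $q-1>q/\ell+1$. This gives (i). For (iii), take generators of the factors in a decomposition of $A^\times$ into $\FF_q^\times$ and cyclic $\ell$-groups. In (ii), a root of unity of order $(q-1)/4>2$ generates $\FF_q$. No automorphism inverts it, because $\FF_q$ has odd degree over its prime field.
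\Endproof

\noindent{\bf Proof of the theorem:} If $\zeta_i$ has residue $1$, then $m_i$ is odd, and we replace $\zeta_i$ by $-\zeta_i$. This changes neither $\sigma$ nor the hypothesis. Next we replace $A$ by the local factor of $\ZZ_\ell[\prod\ZZ/m_i]$ which maps onto it. We are then in the situation of Section~\ref{ranktwo}.

Write $n=2\sigma+2d+e$ with $e\in\{0,1\}$, and put $b=x(x-1)Q$. Then $d\ge\sigma+7=\deg b+5$. As $x$ and $x-1$ are squares modulo $Q$, the conditions \eqref{cong} hold on some invertible residue class modulo $b$ over $\QQ$. Let $T$ be the space of monic polynomials of degree $d$ in this class. We apply Prop.~\ref{big2} to $\F=\E_1\otimes\N$.

At $1$, and at $0$ if $e=0$, the local monodromy of $\F\otimes\K_f$ is an elementary matrix with unit entry. At the other singular points, $\alpha_y-1$ is invertible. So all local monodromies are admissible.

The monodromy group of $\F$ contains the scalars $\zeta_i$. It also contains a dense subgroup of $\SL_2(\ZZ_\ell)$. Indeed, the monodromies of type ${\rm I}_2$ and ${\rm I}_1$ have a product of trace $0$, so their vanishing cycles form a basis.

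Let $A_0\subset A\times A$ be the $\ZZ_\ell$-algebra generated by the pairs $(\zeta_i,\zeta_i^{-1})$. It maps onto both factors. The two resulting maximal ideals of $A_0$ are distinct, since otherwise an automorphism of the residue field would invert all the $\zeta_i$. Being a product of local rings, $A_0$ contains $(1,0)$, and so $A_0=A\times A$. Therefore the pairs $(\alpha,\alpha^{-1})$ span $M_2(A)^2$.

By Prop.~\ref{big2} and \eqref{dim}, the groups $\Hp(\PP^1,\E_f\otimes\N)$ form a lisse sheaf on $T^\circ$ with geometric monodromy group $\SL_n(A)$. The ring $A$ is reduced and torsion-free, so Prop.~\ref{det2} shows that the determinant is trivial at the rational points. We conclude by Lemma~\ref{line}.
\Endproof

\subsection{A necessary condition.}
The following result completes the proof of Theorem~I.

\begin{thm}\label{converse}
Let $A$ be a local profinite ring of residue characteristic $\ell$, and let $n\ge2$. If $\SL_n(A)$ occurs regularly with finite ramification over $\QQ(t)$, then $A$ is Noetherian, and $A/A_{\rm tors}$ is reduced and finite over $\ZZ_\ell$.
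\end{thm}

\proof Let $\rho:\pi_1(X)\to\SL_n(A)$ be a realization. The group $\pi_1(X_{\bar\QQ})$ is topologically finitely generated, and hence so is the ring $A$. Thus $A$ is a quotient of some $W(\FF_q)[[x_1,\dots,x_r]]$.

The group $\SL_n(A)$ is virtually pro-$\ell$. Choose a prime $p\ne\ell$ which does not divide its order, and at which $X$ and a rational base point have good reduction. By Grothendieck's specialization theorem, the geometric part of $\rho$ factors through $\pi_1(X_{\bar\FF_p})$. Together with the image of a lift of Frobenius, it defines a representation $\rho_p:\pi_1(X_{\FF_p})\to\SL_n(A)$ which is geometrically onto.

Let $\mathfrak p$ be a maximal ideal of $A[1/\ell]$. Its residue field $L$ is finite over $\QQ_\ell$. Suppose that $\mathfrak p\ne\mathfrak p^2$. Then there is a surjection $A[1/\ell]\to L[\epsilon]/(\epsilon^2)$, continuous on $A$. It sends $\rho_p$ to $(1+\epsilon c)\rho_0$, where $c$ is a cocycle with values in ${\rm End}(\rho_0)$.

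The representation $\rho_0$ is absolutely irreducible with trivial determinant, so it is pure of weight $0$ \cite[VII.6]{Laf}. By \cite[3.3.5]{D80}, the weights of $H^1(X_{\bar\FF_p},{\rm End}(\rho_0))$ are $\ge1$. The class of $c$ in this group is fixed by Frobenius, and therefore vanishes. So all geometric traces of $(1+\epsilon c)\rho_0$ lie in $L$. This is absurd, since every element of $A$ is the trace of an element of $\SL_n(A)$.

Hence $\mathfrak p=\mathfrak p^2$ for all $\mathfrak p$, and the Noetherian ring $A[1/\ell]$ is a finite product of $\ell$-adic fields. The ring $A/A_{\rm tors}$ embeds into the product of their rings of integers.
\Endproof

\begin{rem}
If $A_{\rm tors}$ were infinite, then $\rho_p$ would give a representation over some $\FF_{q'}((x))$ with infinite geometric image. This would contradict a conjecture of de Jong \cite{dJ}. Gaitsgory \cite{Ga} proves that conjecture for odd $\ell$, subject to foundational statements listed in his introduction. Whenever it holds, the assumption on the torsion can be dropped from Theorem~I. None of our proofs uses it.
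\end{rem}

\end{document}
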